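\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{notations}{Notations and conventions}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\CH}{CH}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\bG}{\mathbb G}
\newcommand{\bL}{\mathbb L}
\newcommand{\sM}{\mathcal M}
\newcommand{\h}{\mathfrak h}
\newcommand{\g}{\mathfrak g}
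\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\ext}{{\textstyle\bigwedge}}

\begin{document}

\title[Prym varieties associated to $SU(p,q)$]{The general Hodge conjecture for Prym varieties associated to $SU(p,q)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Prym varieties $A$ of a class of cyclic covers of curves, of arbitrary degree and genus, for which the semisimple part of the Hodge group is a product of copies of $SU(p,q)$. The difference $p-q$ is unbounded. We prove the general Hodge conjecture in coniveau one, and the generalized Bloch conjecture on zero-cycles, for every product of a power of $A$ with an abelian variety of CM-type. When $p-q\leq 3$ we prove the whole general Hodge conjecture for these products. For $q\geq2$ and $p-q\geq2$ this requires Tate twists which do not occur in the cohomology of any abelian variety.
\end{abstract}

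\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety over $\bC$, and let $U\subset H^n(X,\bQ)$ be a Hodge substructure. The \emph{Hodge coniveau} of $U$ is the least $c$ with $U^{n-c,c}\neq0$. Grothendieck's general Hodge conjecture \cite{Gro} says that $U$ is supported on a closed subset of codimension $c$. It implies that the Tate twist $U(c)$ occurs in the cohomology of some variety.

Abdulali's approach to this conjecture is to find $U(c)$ in the cohomology of an abelian variety. If this is possible for all $U$, then $X$ is said to be \emph{dominated} by abelian varieties, and the general Hodge conjecture for $X$ follows from the usual one. For unitary Hodge groups he carried this out in the semisimple case, where the signature is $(q,q)$ \cite{A97}, for CM-type \cite{A05}, and for the signatures $(q+1,q)$ \cite{A12} and $(p,1)$ \cite{Ap1}. Two difficulties remain. The conclusion depends on the usual Hodge conjecture for auxiliary varieties, such as Satake's in signature $(p,1)$. Moreover, some twists occur in no abelian variety, as he showed in type III \cite{A02}. The same happens in signature $(p,q)$ when $q\geq2$ and $p-q\geq2$ (Remark~\ref{notdominated}).

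We address both difficulties for the Prym varieties of the cyclic covers which we call \emph{triangular} (Definition~\ref{triangular}). They include all ramified cyclic covers of degree $3$, $4$ or $6$, and, for every $N\geq3$, the curves
\begin{equation}\label{example}
y^N=P_1(x)^\alpha P_2(x)^\beta P_3(x)^\gamma,\qquad \alpha+\beta+\gamma=N,
\end{equation}
where $P_1,P_2,P_3$ are general polynomials of the same degree $e$. The curve \eqref{example} has signature $(2e-1,e-1)$ at every real place. Let $X$ be a product of powers of very general Prym varieties of this kind with an abelian variety of CM-type. We show that every Hodge substructure of the cohomology of $X$ without holomorphic forms is supported on a divisor, and that $X$ satisfies the generalized Bloch conjecture. If $p-q\leq3$, then $X$ satisfies the whole general Hodge conjecture. Theorem~\ref{main} and Proposition~\ref{generic} give the exact hypotheses. We do not treat all abelian varieties of signature $(p,q)$, and for $p-q\geq4$ we obtain in general only the fraction $1/(p-q-2)$ of the predicted coniveau.

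Schoen \cite{S88} constructed exceptional cycles on Prym varieties with $p=q$, and used cyclic covers to prove cases of the general Hodge conjecture of CM-type \cite{S89}. Vial \cite{Vial} proved the general Hodge and Bloch conjectures for the Lefschetz part of the cohomology of abelian varieties of totally real type; our passage from coniveau to zero-cycles follows his. Two recent preprints of OpenAI prove the usual Hodge conjecture for abelian varieties of CM-type \cite{CM} (see also \cite{survey}) and for powers of Jacobians of very general abelian covers \cite{Gale}. We use the first of them, through Lemma~\ref{cm} only.

The proof has two ingredients. One is to divide the exterior powers of the eigenspaces of $H^1$ by motives of CM-type, instead of by powers of the Lefschetz motive. This is a version, for algebraic cycles, of semidomination \cite{Ap1} and of van Geemen's half twist \cite{vG,vGI}. The other is a geometric construction which performs the first division (Theorem~\ref{key}). We show that a quotient of $C^{q+1}\times F$, where $C$ is the cover and $F$ is a quotient of a Fermat curve, is fibered in Fano hypersurfaces defined by trinomials. The Fano inequality turns out to be the inequality predicted by the Hodge numbers. The use of quotients with few zero-cycles to study exterior powers appears in Voisin's work \cite{Voi}.

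\begin{notations}
Varieties are over $\bC$, and $\Qb$ is a subfield of $\bC$. We write $G(A)$ for the Hodge group of an abelian variety $A$, and $G'$ for the derived group of $G$. The fractional part of $x$ is $\langle x\rangle$. A variety is called rationally connected if a smooth projective model of it is.
\end{notations}

\section{Preliminaries}

\subsection{Abelian motives}

A \emph{motive} is a contravariant Chow motive with coefficients in $\Qb$. We write $\h(Y)$ for the motive of $Y$, and $\bL$ for the Lefschetz motive. Quotients of smooth projective varieties by finite groups also have motives \cite[Example 16.1.13]{Ful}. A motive is \emph{effective} if it is a direct summand of $\h(Y)$ for some smooth projective $Y$, not necessarily connected. It is \emph{abelian} if it is a direct summand of a finite sum of motives $\h(A)\otimes\bL^s$, with $A$ an abelian variety and $s\in\bZ$.

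Abelian motives modulo homological equivalence form a semisimple abelian category \cite{Lie,Jan}, and their homologically trivial endomorphisms are nilpotent \cite{Kim}. Consequently, decompositions modulo homological equivalence lift to Chow motives, and a morphism of abelian motives which is injective on cohomology is split injective. We shall use these facts freely.

The Betti cohomology $H(M)$ of a motive is a $\Qb$-vector space, and $H(M)\otimes_{\Qb}\bC$ is a sum of Hodge components $H^{a,b}(M)$. An element $\sigma\in\Gal(\Qb/\bQ)$ acts on coefficients and gives a conjugate motive $\sigma M$, which is effective if $M$ is. If $H(M)$ is nonzero and has a single weight, we put
\[
\nu_M(\sigma)=\min\{\,b\mid H^{a,b}(\sigma M)\neq0\text{ for some }a\,\},\qquad c(M)=\min_\sigma\nu_M(\sigma).
\]

A \emph{CM line} is a motive of rank one which is a direct summand of $\h^w(E)\otimes\bL^s$ for an abelian variety $E$ of CM-type. CM lines are invertible, and are closed under tensor products and inverses. The motive $\h^w(E)$ is a direct sum of effective CM lines.

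\begin{lemma}\label{cm}
A CM line $\delta$ is determined up to isomorphism by $\nu_\delta$. If $\nu_\delta\geq0$, then $\delta$ is effective.
\end{lemma}

\begin{proof}
We use two theorems. Every rational Hodge class on an abelian variety of CM-type is algebraic \cite{CM}. Every effective Hodge structure of CM-type occurs in the cohomology of an abelian variety of CM-type \cite[Theorem 3]{A05}.

Given two CM lines, we may use the same $E$ for both. The Mumford--Tate torus of $E$ acts on their cohomology by characters. The function $\nu$ records the values of such a character on the Galois conjugates of the Hodge cocharacter, and these conjugates generate the torus. Thus lines with the same $\nu$ have the same character. An isomorphism between their cohomology groups is then induced by a $\Qb$-linear combination of Hodge classes, which is algebraic.

If $\nu_\delta\geq0$, the conjugates of $H(\delta)$ span an effective rational Hodge structure of CM-type. It embeds in the cohomology of an abelian variety $E'$ of CM-type. The embedding is algebraic, so $\delta$ is a direct summand of $\h(E')$.
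\end{proof}

\subsection{Cyclic covers}

Let $N\geq3$ and $\zeta=e^{2\pi i/N}$. Let $C\to B$ be a ramified cyclic cover of degree $N$ of connected smooth projective curves, and let $g$ be the genus of $B$. Choose a generator $\tau$ of the Galois group, and write
\[
\bC(C)=\bC(B)(y),\qquad y^N=\varphi\in\bC(B),\qquad \tau^*y=\zeta y.
\]
Let $z_1,\dots,z_n$ be the branch points. Their \emph{exponents} are the integers $0<a_i<N$ with $a_i\equiv\ord_{z_i}\varphi\pmod N$. The sum of the exponents is divisible by $N$.

For $j\in(\bZ/N)^\times$, let $V_j$ be the summand of $\h^1(C)$ on which $\tau^*$ acts as $\zeta^j$. The \emph{Prym variety} of the cover is the abelian subvariety $A$ of the Jacobian of $C$ with $\h^1(A)\cong\bigoplus_jV_j$. Each $V_j$ has rank $r=2g-2+n$, which we assume to be positive. The Chevalley--Weil formula gives
\begin{equation}\label{cw}
h^{0,1}(V_j)=h^{1,0}(V_{-j})=g-1+\sum_i\langle ja_i/N\rangle.
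\end{equation}
The cup product identifies $V_{-j}$ with $V_j^\vee\otimes\bL$. We denote by $\ext^kV_j$ the part of $V_j^{\otimes k}\subset\h(C^k)$ which is invariant under permutations of the factors of $C^k$. Its cohomology is $\ext^kH(V_j)$.

Let $\Gamma_k\subset\mu_N^k\rtimes S_k$ be the kernel of the product map to $\mu_N$. Then $Y_k=C^k/\Gamma_k$ is the $\mu_N$-cover of the symmetric product $B^{(k)}$ given by $v^N=\prod_t\varphi(x_t)$. It is branched along the divisors $z_i+B^{(k-1)}$, with exponents $a_i$. For $\sM\in\Pic^k(B)$, let $\ell_i$ be the linear form on $H^0(B,\sM)$ given by evaluation at $z_i$. Suppose that no $\ell_i$ is zero. The divisor $z_i+B^{(k-1)}$ cuts out the hyperplane $\ell_i=0$ on the linear system $|\sM|$. Hence, over the complement of these hyperplanes, $Y_k$ is given by
\begin{equation}\label{fiber}
v^N=\prod_i\ell_i^{a_i}.
\end{equation}

The next proposition is a variant of Schoen's construction \cite{S88}; see also \cite{Gale}. We include a proof of the form we need.

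\begin{proposition}\label{det}
The motive $\ext^rV_j$ is a CM line.
\end{proposition}

\begin{proof}
Let $S=\sum z_i$, and let $Y^\circ\subset Y_r$ be the preimage of $(B\setminus S)^{(r)}$. By the K\"unneth formula, the $\zeta^j$-eigenspace of $H_c^*(Y^\circ,\Qb)$ is the line $\ext^rH(V_j)$. It lies in degree $r$ and has weight $r$.

Consider the fiber of $(B\setminus S)^{(r)}\to\Pic^r(B)$ over $\sM$. If $\sM\neq K_B(S)$, then $H^1(B,\sM(-S))=0$, so the $\ell_i$ are linearly independent. The fiber is the product of an affine space and the torus $\bG_m^n/\bG_m$. By \eqref{fiber}, the $\zeta^j$-eigensheaf of the cover is a nontrivial local system of rank one on it, and so has no cohomology with compact supports. Therefore our line restricts injectively to the part of $Y^\circ$ lying over $K_B(S)$.

For $\sM=K_B(S)$, we may take the $\ell_i$ to be the residues. Their only relation is $\sum\ell_i=0$, and their common kernel has dimension $g$. Let $\Phi\subset\bP^{n-1}$ be the Fermat hypersurface $\sum x_i^N=0$, and let $\Phi^\circ$ be the subset where all $x_i\neq0$. Setting $\ell_i=x_i^N$ and $v=\prod x_i^{a_i}$ defines a finite morphism
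\[
\Theta^\circ=\bA^g\times\Phi^\circ\longrightarrow Y^\circ
\]
whose image is a union of components of the part over $K_B(S)$. Since $\mu_N$ permutes those components transitively, our line injects into $H_c^r(\Theta^\circ,\Qb)$.

Choose a smooth compactification $\Theta$ of $\Theta^\circ$ which maps to both $Y_r$ and $\bP^g\times\Phi$. Pulling back to $\Theta$ and pushing forward gives a morphism $\ext^rV_j\to\h(\bP^g\times\Phi)$. On cohomology, it is the injection just constructed, followed by $H_c^r(\Theta^\circ)\to H^r(\bP^g\times\Phi)$. The kernel of the latter map has weights less than $r$, so the composite is injective. By \cite{SK}, $\h(\Phi)$ is a direct summand of a sum of Tate twists of motives of products of Fermat curves. The Jacobians of Fermat curves are of CM-type, and the result follows.
\end{proof}

\begin{definition}\label{triangular}
The cover is \emph{triangular} in either of the following cases.
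\begin{enumerate}
\item[(I)] For some choice of $\tau$, the exponents consist of $e\geq0$ copies of one triple $(\alpha,\beta,\gamma)$ of positive integers with sum $N$, and of $f\geq0$ pairs $(b_t,N-b_t)$.
\item[(II)] $N=4$ or $N=6$. Here we choose $\tau$ so that $h^{1,0}(V_1)\geq h^{0,1}(V_1)$, and we let $(\alpha,\beta,\gamma)$ be $(1,1,2)$ or $(1,2,3)$, respectively.
\end{enumerate}
We put $p=h^{1,0}(V_1)$, $q=h^{0,1}(V_1)$ and $d=p-q$.
\end{definition}

Every ramified cyclic cover of degree $3$ falls under (I). In case (I), formula \eqref{cw} gives $q=g-1+e+f$ and $d=e$.

Given a triangular cover, let $F$ be the smooth projective curve, possibly disconnected, defined by
\[
w^N=t_1^\alpha t_2^\beta t_3^\gamma,\qquad t_1+t_2+t_3=0.
\]
Define $\xi_j\subset\h^1(F)$ in the same way as $V_j$. The components of $F$ are quotients of a Fermat curve, so $\xi_j$ is an effective CM line. Also $\xi_j\otimes\xi_{-j}\cong\bL$. By \eqref{cw}, the Hodge numbers $(h^{1,0},h^{0,1})$ of $V_j$ are $(p,q)$ if $\xi_j$ has type $(1,0)$, and $(q,p)$ if $\xi_j$ has type $(0,1)$. Hence, for $0\leq k\leq r$,
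\begin{equation}\label{nu}
\nu_{\wedge^kV_j}=
\begin{cases}
0&\text{if }k\leq q,\\
(k-q)\,\nu_{\xi_j}&\text{if }q\leq k\leq p,\\
d\,\nu_{\xi_j}+k-p&\text{if }p\leq k.
\end{cases}
\end{equation}
Lemma~\ref{cm} and Proposition~\ref{det} now give $\ext^rV_j\cong\xi_j^{d}\otimes\bL^q$. The perfect pairing $\ext^kV_j\otimes\ext^{r-k}V_j\to\ext^rV_j$ then yields
\begin{equation}\label{dual}
\ext^kV_j\cong\ext^{r-k}V_{-j}\otimes\xi_j^d\otimes\bL^{k-p}.
\end{equation}

\section{Divisibility}

In this section we reduce the study of all powers of a Prym variety to that of the finitely many motives $\ext^kV_j$.

\begin{definition}
Let $0<\theta\leq1$. An abelian motive $M$ of a single weight is \emph{$\theta$-divisible} if there is a CM line $\delta$ such that $M\otimes\delta^{-1}$ is effective and $\nu_\delta\geq\theta\,\nu_M$.
\end{definition}

\begin{lemma}\label{divide}
If $M$ is $\theta$-divisible and $c\leq c(M)$, then $M\otimes\bL^{-\lceil\theta c\rceil}$ is effective.
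\end{lemma}

\begin{proof}
The function $\nu_\delta$ takes integer values, so $\nu_\delta\geq\lceil\theta c\rceil$. By Lemma~\ref{cm}, $\delta\otimes\bL^{-\lceil\theta c\rceil}$ is effective. Now tensor with $M\otimes\delta^{-1}$.
\end{proof}

Let $A_1,\dots,A_s$ be polarized abelian varieties, some of which are given as Prym varieties of cyclic covers. For these, let $H_i$ be the centralizer of the Galois group of the cover in $Sp(H^1(A_i,\bQ))$. It is a unitary group, and over $\Qb$ it becomes $\prod_jGL(H(V_j))$, where $j$ runs over $(\bZ/N)^\times$ modulo $\pm1$. If the cover is triangular, then $H_i'(\bR)$ is a product of copies of $SU(p,q)$. For the other $A_i$, let $H_i=Sp(H^1(A_i,\bQ))$. The Hodge group of $\prod A_i$ is contained in $H=\prod H_i$.

\begin{definition}
The collection $A_1,\dots,A_s$ is \emph{Hodge general} if $G'(\prod A_i)=H'$.
\end{definition}

\begin{theorem}\label{reduction}
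Let $A_1,\dots,A_s$ be Hodge general. Suppose that, for each Prym variety among them, all the motives $\ext^kV_j$ are $\theta$-divisible. Let $X$ be isogenous to $A_1^{n_1}\times\dots\times A_s^{n_s}\times E$, with $E$ of CM-type. Then for all $n,c\geq0$ there is a direct summand $M_{n,c}$ of $\h^n(X)$ such that
\begin{enumerate}
\item $H(M_{n,c})$ contains every Hodge substructure of $H^n(X,\bQ)$ of Hodge coniveau at least $c$;
\item $M_{n,c}\otimes\bL^{-\lceil\theta c\rceil}$ is effective.
\end{enumerate}
\end{theorem}

\begin{proof}
Call a motive \emph{basic} if it is one of the $\ext^kV_j$, or the primitive part of $\h^k(A_i)$ with $H_i$ symplectic and $k\leq\dim A_i$. A basic motive of the second kind is effective and has $\nu=0$. Thus all basic motives are $\theta$-divisible.

Consider tensor products of the motives $V_j$ and $\h^1(A_i)$. By classical invariant theory, every $H$-equivariant map between their cohomology groups is built from permutations, the polarization pairings and their inverses. It is therefore induced by a morphism of motives, once the weights are made equal by a power of $\bL$. It follows that $\h^a(\prod A_i^{n_i})$ is a direct sum of motives whose cohomology is irreducible under $H_{\Qb}$.

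Let $\lambda$ be the highest weight of such a summand. In the standard coordinates, the absolute values of the entries of $\lambda$ add up to $a-2b$ for some integer $b\geq0$. Separate the positive and negative entries, and cut the resulting Young diagrams into columns. This expresses $\lambda$ as the sum of the highest weights of basic motives $W_1,\dots,W_t$ of total weight $a-2b$. By the previous paragraph, the summand is isomorphic to $\bL^b$ times the Cartan component of $W_1\otimes\dots\otimes W_t$, that is, the component with highest weight $\lambda$.

We now decompose the motive of $E$ into CM lines. We find that $\h^n(X)$ is a direct sum of motives $M$ such that $H(M)$ is irreducible under $H'_{\Qb}$, and $M$ is the Cartan component of
\[
\eta\otimes W_1\otimes\dots\otimes W_t
\]
for some effective CM line $\eta$ and basic motives $W_i$. We claim that
\begin{equation}\label{additive}
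\nu_M=\nu_\eta+\nu_{W_1}+\dots+\nu_{W_t}.
\end{equation}
Since $H$ is defined over $\bQ$, the motive $\sigma M$ is the Cartan component of the product of the conjugate factors. Choose a Borel subgroup of $H_\bC$ for which the cocharacter acting on $H^{a,b}$ by $z^{a-b}$ is dominant. On an irreducible representation, the largest value of $a-b$ is attained at the highest weight vector. The product of the highest weight vectors of the factors lies in the Cartan component. This proves \eqref{additive}.

Let $\delta_i$ be a CM line showing that $W_i$ is $\theta$-divisible, and put $\delta=\eta\otimes\delta_1\otimes\dots\otimes\delta_t$. Then $M\otimes\delta^{-1}$ is a direct summand of $\bigotimes_i(W_i\otimes\delta_i^{-1})$, so it is effective. By \eqref{additive} and the inequality $\nu_\eta\geq0$, we have $\nu_\delta\geq\theta\nu_M$. Thus $M$ is $\theta$-divisible.

Let $M_{n,c}$ be the sum of those $M$ with $c(M)\geq c$. Lemma~\ref{divide} gives (2). Let $U$ be a Hodge substructure as in (1), and suppose that the projection $U_{\Qb}\to H(M)$ is nonzero. It commutes with $G(X)$, whose derived group acts as $H'$, so it is surjective. Since $U$ is rational, all the conjugate projections $U_{\Qb}\to H(\sigma M)$ are surjective too. They preserve Hodge types, so $c(M)\geq c$. This proves (1).
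\end{proof}

\section{Trinomial hypersurfaces}

We say that linear forms on $\bC^{m+1}$ are in \emph{general position} if any $m+1$ or fewer of them are linearly independent. We shall use Zhang's theorem \cite{Zha}: a projective variety with klt singularities and ample anticanonical divisor is rationally connected.

\begin{lemma}\label{klt}
Let $\mu_1,\mu_2,\mu_3$ be nonconstant monomials in disjoint sets of coordinates on $\bA^s$, and let $d_i$ be the largest exponent in $\mu_i$. If $\sum1/d_i>1$, then the hypersurface $D\colon\mu_1+\mu_2+\mu_3=0$ is normal and klt.
\end{lemma}

\begin{proof}
For $w\in\bR_{\geq0}^s$, let $w(\mu_i)$ be the weight of $\mu_i$, and put $o(w)=\min_iw(\mu_i)$. Choose a regular subdivision of $\bR_{\geq0}^s$ on whose cones $o$ is linear. Any sum of two or three of the $\mu_i$ has a smooth zero set in the torus, because the variables are disjoint. Hence, in the toric variety of the subdivision, the strict transform of $D$ is smooth and transverse to all orbits \cite{Kho}. We thus have a log resolution of $(\bA^s,D)$.

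The toric divisor with primitive vector $w$ has log discrepancy $\sum_aw_a-o(w)$. This is positive, since $\sum_aw_a>0$ and
\[
\sum_aw_a\geq\sum_i\frac{w(\mu_i)}{d_i}\geq o(w)\sum_i\frac1{d_i}.
\]
So the pair is purely log terminal, and $D$ is normal and klt by \cite[5.50, 5.51]{KM}.
\end{proof}

\begin{proposition}\label{rc}
The following varieties $W$ are irreducible and rationally connected.
\begin{enumerate}
\item The hypersurface $u_1R_1+u_2R_2+u_3R_3=0$ in $\bP^e$. Here $e\geq1$, the $u_i$ are general constants, each $R_i$ is a product of $e$ linear forms, and the $3e$ forms are in general position.
\item The hypersurface $R+x^{N/\beta}+y^{N/\gamma}=0$ in $\bP(1^{m+1},\beta m,\gamma m)$. Here $(N,\beta,\gamma)$ is $(4,1,2)$ or $(6,2,3)$, $m\geq1$, and $R=\prod\ell_i^{a_i}$ has degree $Nm$, with $0<a_i<N$ and the $\ell_i$ in general position on $\bC^{m+1}$.
\end{enumerate}
\end{proposition}

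\begin{proof}
(1) If $e=1$, then $W$ is a point. Let $e\geq2$. By Bertini's theorem, $W$ is smooth away from $R_1=R_2=R_3=0$. At a point of this locus, the linear forms which vanish are part of a system of local coordinates. After we multiply three of these coordinates by units, the equation of $W$ is as in Lemma~\ref{klt}, with all $d_i=1$. So $W$ is normal and klt. It is connected, hence irreducible, and $K_W=\mathcal O_W(-1)$. Zhang's theorem applies.

(2) Let $\widehat W\subset\bA^{m+3}\setminus\{0\}$ be the punctured cone over $W$. It is irreducible, because $x^{N/\beta}+y^{N/\gamma}+\kappa$ is irreducible for every constant $\kappa\neq0$. At a singular point we have $x=y=R=0$. Near such a point, $R$ is a monomial in suitable analytic coordinates, with exponents less than $N$. Since $\beta+\gamma=N-1$, we have
\[
\frac1{N-1}+\frac\beta N+\frac\gamma N>1.
\]
Thus $\widehat W$ is normal and klt by Lemma~\ref{klt}.

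The group $\bG_m$ acts on $\widehat W$ with finite stabilizers. They are trivial unless the first $m+1$ coordinates vanish, which happens in codimension $m+1\geq2$. Locally, then, $W$ is the quotient of a klt variety by a finite group acting freely in codimension one. So $W$ is klt \cite[5.20]{KM}, and adjunction gives
\[
K_W=\mathcal O_W\bigl(Nm-(m+1)-\beta m-\gamma m\bigr)=\mathcal O_W(-1).
\]
Zhang's theorem applies again.
\end{proof}

The next theorem holds for every triangular cover, general or not.

\begin{theorem}\label{key}
For a triangular cover with $p>q$, the motive $\ext^{q+1}V_j\otimes\xi_j^{-1}$ is effective for every $j\in(\bZ/N)^\times$.
\end{theorem}

\begin{proof}
Put $k=q+1$ and $m=k-g$. By \eqref{cw}, $m=\sum a_i/N\geq1$. Let
\[
M=\ext^kV_j\otimes\xi_{-j}.
\]
We must show that $M\otimes\bL^{-1}$ is effective. Let $Z$ be a resolution of the quotient of $Y_k\times F$ by the diagonal action of $\mu_N$. This group acts on $\ext^kV_j\subset\h(Y_k)$ and on $\xi_{-j}$ by inverse characters, so $M$ is a direct summand of $\h(Z)$.

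We claim that every component of a general fiber of $Z\to\Pic^k(B)$ is rationally connected.

A general line bundle of degree at least $g-1$ is nonspecial. Hence for general $\sM\in\Pic^k(B)$ we have $|\sM|=\bP^m$, and the forms $\ell_i$ are in general position. Identify the line $t_1+t_2+t_3=0$ with $\bP^1$. By \eqref{fiber}, the fiber over $\sM$ is birational to the cover
\begin{equation}\label{cover}
v^N=\frac{\prod_i\ell_i^{a_i}}{t_1^\alpha t_2^\beta t_3^\gamma}
\end{equation}
of $\bP^m\times\bP^1$. The right side matters only modulo $N$-th powers.

In case (II), let $W$ be as in Proposition~\ref{rc}(2), with $R=\prod\ell_i^{a_i}$. The formula $(t_1:t_2:t_3)=(R:x^{N/\beta}:y^{N/\gamma})$ defines a dominant rational map $W\dashrightarrow\bP^m\times\bP^1$. As $\alpha=1$, the right side of \eqref{cover} pulls back to $(xy)^{-N}$. So $W$ dominates a component of the cover. The components are permuted transitively by $\mu_N$, and the claim follows in this case.

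In case (I) we have $m=e+f$ and $e\geq1$. Let $R_1,R_2,R_3$ be the products of the forms $\ell_i$ belonging to the first, second and third members of the $e$ triples. Let $\ell_t',\ell_t''$ be the forms belonging to the $t$-th pair. Define a rational map from $\bP^m\times\bP^1$ to the torus $T=(\bG_m^3/\bG_m)\times\bG_m^f$ by
\[
(u_1:u_2:u_3)=\Bigl(\frac{t_1}{R_1}:\frac{t_2}{R_2}:\frac{t_3}{R_3}\Bigr),\qquad s_t=\frac{\ell_t'}{\ell_t''}.
\]
Then \eqref{cover} is the pullback of the cover
\[
T'\colon\quad v^N=u_1^{-\alpha}u_2^{-\beta}u_3^{-\gamma}\prod_ts_t^{b_t}
\]
of $T$. The components of $T'$ are tori, hence rational.

For general $s$, the equations $\ell_t'=s_t\ell_t''$ define a subspace $\bP^e\subset\bP^m$ on which the $3e$ factors of $R_1R_2R_3$ are in general position and no $\ell''_t$ vanishes identically. Indeed, these conditions are open, and they hold at $s=0$. The fiber over a general point $(u,s)\in T$ is therefore birational to the hypersurface
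\[
u_1R_1+u_2R_2+u_3R_3=0
\]
in this $\bP^e$. It is irreducible and rationally connected by Proposition~\ref{rc}(1). Thus each component of \eqref{cover} dominates a rational variety with rationally connected general fiber. By Graber, Harris and Starr \cite[Corollary 1.3]{GHS}, it is rationally connected. The claim is proved.

In each component of $Z$, choose a smooth complete intersection of very ample divisors of dimension $g$. Let $S$ be their union. It meets every component of a general fiber. By the claim, $\CH_0(S)\to\CH_0(Z)$ is surjective. By Bloch and Srinivas \cite{BS}, the diagonal of $Z$ is the sum of a rational cycle supported on $S\times Z$ and one supported on $Z\times D$, for some divisor $D$. Consequently $\h(Z)$, and hence $M$, is a direct summand of
\[
\h(S)\oplus\bigl(\h(\widetilde D)\otimes\bL\bigr),
\]
where $\widetilde D$ is a resolution of $D$.

Let $M'$ be an indecomposable summand of $M$. Since $M'$ is abelian, its endomorphism ring is local. So $M'$ is a direct summand of $\h(S)$ or of $\h(\widetilde D)\otimes\bL$. In the second case $M'\otimes\bL^{-1}$ is effective.

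In the first case, Poincar\'e duality on $S$ shows that $M'^\vee\otimes\bL^g$ is effective. The polarization of $\h^1(C)^{\otimes k}\otimes\h^1(F)$ pairs $M'$ perfectly with its complex conjugate $\overline{M'}$, by the Hodge--Riemann relations. Thus $M'^\vee\cong\overline{M'}\otimes\bL^{-k-1}$. Conjugating, we see that $M'\otimes\bL^{-m-1}$ is effective, and so $M'\otimes\bL^{-1}$ is effective in this case too.
\end{proof}

\section{Abelian varieties associated to $SU(p,q)$}

We first check that very general triangular covers have Hodge general Prym varieties. The argument is of a standard kind.

\begin{proposition}\label{generic}
Fix $N$, $g$, and the exponents $a_1,\dots,a_n$ of a triangular cover with $p>q$. Assume that $n\geq5$, that the exponents generate $\bZ/N$, and that some nonempty proper subset of them has sum divisible by $N$. Then, for a very general cover with these data, the Prym variety and the Jacobian of the base form a Hodge general collection. The same is true for any finite set of such covers, chosen independently.
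\end{proposition}

In case (I), the hypotheses hold whenever $e\geq1$, $e+f\geq2$ and $\gcd(\alpha,\beta,\gamma)=1$.

\begin{proof}
All covers with the given data are topologically equivalent \cite{Nie}. Let $J$ be a set of representatives for $(\bZ/N)^\times$ modulo $\pm1$. Write $U_j=H(V_j)\otimes\bC$, with its hermitian intersection form. Let $\Lambda$ be the group of lifts to $C$, commuting with $\tau$, of mapping classes of $B$ which fix the branch points. Let $\g$ be the Lie algebra of the Zariski closure of $\Lambda$ in $\prod_{j\in J}GL(U_j)$.

The Mumford--Tate group of a very general cover contains a subgroup of finite index of the monodromy group \cite[Proposition 7.5]{Del}. So it suffices to prove that
\begin{equation}\label{big}
\g\supset\bigoplus_{j\in J}\fsl(U_j).
\end{equation}
The Jacobian of the base may then be added by Goursat's lemma, since $\Lambda$ maps onto a subgroup of finite index in $Sp_{2g}(\bZ)$, and $\mathfrak{sp}_{2g}\not\cong\fsl_r$ for $r\geq3$. For independent covers, the monodromy group is the product of the individual ones.

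Suppose first that $g=0$. The group $\Lambda$ is generated by $\tau$, which acts by scalars, and by twists $T_{st}$ around pairs of branch points. The twist $T_{st}$ acts on $U_j$ as a pseudo-reflection with determinant $\zeta^{\pm j(a_s+a_t)}$, the sign depending only on conventions \cite{DM}. The representation $U_j$ is irreducible. Indeed, moving one branch point already gives the middle convolution of a local system of rank one, which is irreducible \cite[Chapters 2--3]{KRLS}.

Take a simple closed curve enclosing a nonempty proper subset of branch points whose exponents have sum divisible by $N$. Its lifts to $C$ are closed, and define a class $\delta_j\in U_j$. The local system is nontrivial on both sides of the curve, so $\delta_j\neq0$ by the Mayer--Vietoris sequence. Thus the Dehn twist along this curve acts as a nontrivial transvection.

The transvection lies in the identity component of the Zariski closure of $\Lambda$ in $GL(U_j)$. The isotypic components of $U_j$ under that group are permuted transitively by $\Lambda$. The transvection acts nontrivially on one of them, which must be irreducible and of dimension at least two. Pseudo-reflections cannot permute such components nontrivially, so there is only one. By \cite[Theorem 1.5]{KESDE}, the derived Lie algebra is $\fsl(U_j)$ or $\mathfrak{sp}(U_j)$. The exponents are not all equal to $N/2$, because $p>q$. Hence some $T_{st}$ has determinant different from $1$. As $r\geq3$, it does not normalize a symplectic algebra. So the image of $\g$ contains $\fsl(U_j)$.

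In case (II) the set $J$ has one element, and \eqref{big} follows. In case (I) we apply the Goursat--Kolchin--Ribet criterion \cite[Proposition 1.8.2]{KESDE}. We must exclude that $U_{j'}$ is the twist of $U_j$, or of its dual, by a character, for $j\neq j'$ in $J$. Since $r\geq3$, such a character would be trivial on each $T_{st}$. Comparing determinants, we find that one of $j'\pm j$ annihilates all $a_s+a_t$ modulo $N$. It annihilates $\gamma\equiv-(\alpha+\beta)$, and therefore every exponent. So $j'=\pm j$, a contradiction.

We now use induction on $g$. Write $B$ as the connected sum of a surface $B'$ containing the branch points and a torus over which the cover is trivial. Then $U_j=U_j'\oplus P$, where $P$ is the first cohomology of the torus. By induction, $\g$ contains $\bigoplus_j\fsl(U_j')$. It also contains $\fsl(P)$, acting diagonally.

Choose a simple closed curve on $B'$ whose lifts are closed and define nonzero classes $\delta_j\in U_j'$. We may use the curve above if $B'$ is a sphere, and the meridian of the last torus attached otherwise. Its band sum with a meridian of the new torus has class $\delta_j+\varepsilon_j$, with $0\neq\varepsilon_j\in P$. The logarithm of the corresponding transvection lies in $\g$, and has a nonzero component in each of
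\[
\Hom(P,U_j'),\qquad\Hom(U_j',P)\qquad(j\in J).
\]
Since $\dim U_j'\geq3$, these spaces are distinct isotypic components of $\bigoplus_j\mathfrak{gl}(U_j)$ under $\bigoplus_j\fsl(U_j')$. So $\g$ meets each of them nontrivially. Each is irreducible under $\fsl(U_j')\oplus\fsl(P)$, so $\g$ contains them all. They generate $\bigoplus_j\fsl(U_j)$, which proves \eqref{big}.
\end{proof}

\begin{theorem}\label{main}
Let $A_1,\dots,A_s$ be a Hodge general collection in which the Prym varieties come from triangular covers. Let $\ell\geq1$ be an integer such that $p-q\leq\ell+2$ for each of these covers. Let $X$ be isogenous to $A_1^{n_1}\times\dots\times A_s^{n_s}\times E$, where $E$ is any abelian variety of CM-type.
\begin{enumerate}
\item Every Hodge substructure of $H^n(X,\bQ)$ of Hodge coniveau $c$ is supported on a closed subset of codimension at least $\lceil c/\ell\rceil$. In particular, the general Hodge conjecture holds for $X$ in coniveau one.
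\item If $p-q\leq3$ for each cover, then the general Hodge conjecture holds for $X$.
\item If $\Gamma\in\CH^{\dim X}(X\times X)_\bQ$ and $\Gamma^*$ annihilates $H^{n,0}(X)$ for all $n$, then $\Gamma_*$ is nilpotent on $\CH_0(X)_\bQ$.
\end{enumerate}
\end{theorem}

\begin{proof}
We show that $\ext^kV_j$ is $(1/\ell)$-divisible for each of the covers. In each case below we give a CM line $\delta$ such that $\ext^kV_j\otimes\delta^{-1}$ is effective.
\begin{itemize}
\item If $k\leq q$, take $\delta$ trivial.
\item If $k\geq p$, take $\delta=\xi_j^d\otimes\bL^{k-p}$, and use \eqref{dual}.
\item If $k=p-1>q$, take $\delta=\xi_j^{d-1}$. Here \eqref{dual} gives
\[
\ext^{p-1}V_j\cong\bigl(\ext^{q+1}V_{-j}\otimes\xi_{-j}^{-1}\bigr)\otimes\xi_j^{d-1},
\]
and the first factor is effective by Theorem~\ref{key}.
\item If $q+1\leq k\leq p-2$, take $\delta=\xi_j$. The motive $\ext^kV_j$ is a direct summand of $\ext^{q+1}V_j\otimes\ext^{k-q-1}V_j$, so Theorem~\ref{key} applies again.
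\end{itemize}
By \eqref{nu}, we have $\nu_\delta=\nu_{\wedge^kV_j}$ in the first three cases. In the last case, $\nu_{\wedge^kV_j}=(k-q)\nu_\delta$, and $k-q\leq d-2\leq\ell$. Thus Theorem~\ref{reduction} applies with $\theta=1/\ell$.

Put $c'=\lceil c/\ell\rceil$. The motive $M_{n,c}$ is a direct summand of $\h(Y)\otimes\bL^{c'}$ for some smooth projective $Y$. Its cohomology is therefore the image of a morphism $\h(Y)\otimes\bL^{c'}\to\h(X)$. Such a morphism is a cycle of dimension $\dim X-c'$ on $Y\times X$. The projection of its support to $X$ has codimension at least $c'$, and supports $H(M_{n,c})$. This proves (1). Taking $\ell=1$ gives (2).

For (3), write $\h(X)=M'\oplus M''$ with $M''=\bigoplus_nM_{n,1}$, and let $\pi$ be the projector onto $M'$. A zero-cycle is a morphism $z$ from $\h(X)$ to the unit motive, and $\Gamma_*z=z\circ\Gamma^*$. For $Y$ connected, the morphisms from $\h(Y)\otimes\bL$ to the unit motive form the group $\CH^{\dim Y+1}(Y)_{\Qb}=0$. Hence every zero-cycle vanishes on $M''$, and
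\[
\Gamma_*z=z\circ(\pi\Gamma^*\pi).
\]
By hypothesis, $\Gamma^*H^n(X,\bQ)$ contains no holomorphic forms, so it lies in $H(M_{n,1})$. Thus $\pi\Gamma^*\pi$ is homologically trivial, and therefore nilpotent.
\end{proof}

\begin{remark}
For every $N\geq3$, Proposition~\ref{generic} provides examples of every signature with $1\leq q<p\leq2q+1$. For instance, take the curves \eqref{example} with $\gcd(\alpha,\beta,\gamma)=1$ and very general $P_i$. Quadratic $P_i$ give products of copies of $SU(3,1)$, and for these Theorem~\ref{main} proves the general Hodge conjecture, which \cite{Ap1} reduces to the usual one. Cubic $P_i$ give products of copies of $SU(5,2)$, and the whole conjecture holds again. If $N$ is prime, these Prym varieties are the full Jacobians.
\end{remark}

\begin{remark}\label{notdominated}
Let $A$ be a Hodge general Prym variety of a triangular cover with $q\geq2$ and $p-q\geq2$. Let $U$ be the rational Hodge structure of weight $q+2$ underlying $\bigoplus_j\ext^{q+1}V_j\otimes\xi_{-j}$. It occurs on the product of $A$ with the Jacobian of $F$. By Theorem~\ref{key}, $U(1)$ occurs in the cohomology of a smooth projective variety.

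However, $U(1)$ does not occur in $H^q(A',\bQ)$ for any abelian variety $A'$. By Satake's classification \cite{Sat}, a simple factor $\fsl_r$ of the Lie algebra of $G(A\times A')_\bC$ which comes from $A$ can act on $H^1(A',\bC)$ only through the trivial representation, the standard one, and its dual. The $(q+1)$-st exterior power does not occur in a tensor product of fewer than $\min(q+1,p-1)=q+1$ of these.
\end{remark}

\begin{remark}
For $p-q\geq4$, Theorem~\ref{reduction} would give the whole general Hodge conjecture if $\ext^kV_j\otimes\xi_j^{q-k}$ were effective for $q+2\leq k\leq p-2$. We have not proved this.
\end{remark}

\end{document}
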